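\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\err}{\mathrm{err}}

\begin{document}

\title{{\bf On the limits of rounding for unrelated machine scheduling}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show, with no complexity assumption, that the factor $2$ of Lenstra, Shmoys and Tardos for makespan minimization on unrelated machines survives the passage to much stronger relaxations. The sum-of-squares hierarchy has integrality gap $2-o(1)$ up to degree $(\log N)^{\Omega(1)}$. Moreover, no linear or semidefinite relaxation of polynomial size, however it is designed, can be rounded to within $2-\eps$ while preserving marginals, even up to a polynomial factor. The same instances give a polynomial integrality gap for the Santa Claus problem at every constant degree of sum-of-squares.
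\end{abstract}

\section{Introduction}
The guarantee of a rounding algorithm is limited by the relaxation it starts from. When a guarantee resists improvement for decades, one would like to know whether some better relaxation has been overlooked. Bansal \cite{Ban18} combined iterated and randomized rounding, and applied the method to column-sparse programs, spanning trees and scheduling. The central conjectures behind the first two applications, the Koml\'os conjecture and the thin tree conjecture, were recently resolved (see \cite{GFL26,Ope26}). This paper concerns the third.

{\bf Makespan Minimization.} Job $j$ has size $p_{ij}\in(0,\infty]$ on machine $i$. A schedule assigns each job to a machine, and its makespan is the largest total size on a machine. Scale the target makespan to $1$ and discard the pairs $(i,j)$ with $p_{ij}>1$. The assignment LP asks for $x\ge 0$ with
\begin{equation}\label{eq:lp}
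\sum_i x_{ij}=1 \quad\text{for all } j, \qquad\qquad \sum_j p_{ij}x_{ij}\le 1\quad\text{for all } i .
\end{equation}
Lenstra, Shmoys and Tardos \cite{LST90} round any such $x$ to makespan $1+p_{\max}\le 2$. The rounding can also preserve a linear cost \cite{ST93}. With a slightly larger error it can preserve all marginals and satisfy concentration bounds \cite{Ban18}. The best published ratio is $2-1/m$ on $m$ machines \cite{SV05}, and ratios below $3/2$ are NP-hard \cite{LST90}. Beating $2$ is one of the ten open problems in \cite{WS11}.

{\bf Stronger Relaxations.} The assignment LP has integrality gap $2$. The configuration LP does better when a job has the same size on all machines that can run it \cite{Sve12}, but in general its gap is again $2$ \cite{VW14}. This leaves the hope that a few rounds of a hierarchy, or some cleverly designed semidefinite program, will do better.

\subsection{Our Results}
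We rule this out in two senses. Throughout, $N$ is the number of jobs plus the number of machines, and we identify a schedule with its $0$-$1$ vector $(x_{ij})$. We start with the sum-of-squares (SoS, or Lasserre) hierarchy.

\begin{definition}[Pseudo-schedule]
A degree-$D$ pseudo-schedule is a linear functional $\pE$ on polynomials of degree at most $D$ in the $x_{ij}$, with $\pE[1]=1$, that satisfies
\[
\pE[g^2]\ge0,\qquad \pE[g\,(x_{ij}^2-x_{ij})]=0,\qquad
\pE\Big[g\Big(1-\sum_i x_{ij}\Big)\Big]=0,\qquad
\pE\Big[g^2\Big(1-\sum_j p_{ij}x_{ij}\Big)\Big]\ge0
\]
whenever the polynomial in brackets has degree at most $D$.
\end{definition}

\begin{theorem}\label{thm:sos}
For every $D\ge1$ and $\eps\in(0,1/2]$ there is an instance with $N\le(1/\eps)^{O(D^6)}$ that has a degree-$D$ pseudo-schedule, but in which every schedule has makespan at least $2-\eps$.
\end{theorem}

So the gap is $2-N^{-\Omega(1)}$ at any constant degree, and a fixed improvement over $2$ needs degree $\Omega((\log N)^{1/6})$. The same holds if SoS is applied to the configuration LP.

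Our second result allows an arbitrary relaxation. A {\em relaxation} of an instance is a convex set $K$ of vectors $(x_{ij})$ with entries in $[0,1]$ that contains every schedule of makespan at most $1$. It has {\em size} at most $R$ if it is an affine image of an affine section of the cone of $R\times R$ positive semidefinite (psd) matrices. This includes linear programs with $R$ inequalities and any number of extra variables. The set $K$ may depend on the instance in any way, and need not be efficiently constructible.

\begin{definition}[Gap with tolerance]\label{def:tol}
$K$ has gap at most $\rho$ with tolerance $\delta$ if the following holds for every set $F$ of pairs $(i,j)$. If some $x\in K$ has $\sum_{(i,j)\in F}x_{ij}\le\delta$, then some schedule of makespan at most $\rho$ uses no pair of $F$.
\end{definition}

For $\delta=0$ this is the usual integrality gap, taken over the instances obtained by forbidding pairs. Standard rounding methods tolerate much more. Suppose each $x\in K$ can be rounded to a random schedule $X$ of makespan at most $\rho$ with $\E[X_{ij}]\le\Gamma x_{ij}$. By a union bound, $K$ then has gap at most $\rho$ with any tolerance below $1/\Gamma$. The same is true if the rounding preserves any one given nonnegative cost up to a factor $\Gamma$. In particular, \eqref{eq:lp} has gap at most $2$ with any tolerance below $1$.

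\begin{theorem}\label{thm:sdp}
For infinitely many $N$ there is an instance such that every relaxation with gap at most $2-2^{-(\log N)^{1/13}}$ and tolerance $N^{-1/40}$ has size at least $N^{(\log N)^{1/13}}$.
\end{theorem}

In our instances $p_{\max}=1$. So the additive error $p_{\max}$ of \cite{LST90,ST93}, which the rounding of \cite{Ban18} approaches, is optimal for marginal-preserving rounding of {\em any} relaxation of polynomial size.

In the Santa Claus problem \cite{BS06}, items are allocated to players with additive values, so as to maximize the smallest value received.

\begin{corollary}\label{cor:santa}
For every $D\ge1$ and $\eps\in(0,1/2]$ there is a Santa Claus instance with $(1/\eps)^{O(D^6)}$ players and items on which degree-$D$ SoS is feasible for value $1$, while the optimum is at most $\eps$.
\end{corollary}

\subsection{Comparison with Previous Lower Bounds}
For identical machines, gaps slightly above $1$ are known to survive linearly many rounds of hierarchies \cite{KMM18,VVW20}. For unrelated machines we know of no earlier gap above $3/2$ that holds at every constant degree of SoS.

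The closest work is by Bamas \cite{Bam24}, who builds on a construction of Li and Laekhanukit \cite{LL22}. He studies a special case of Santa Claus, in which one looks for an arborescence with large out-degrees in a layered graph. He proves a polynomial gap for {\em one} round of the Sherali--Adams hierarchy, and for more rounds of a weaker ``path hierarchy''. He conjectures that on his instances of depth $\ell$ a gap of $N^{\Omega(1/\ell)}$ survives $\Omega(\ell)$ rounds of Sherali--Adams. Corollary \ref{cor:santa} proves a statement of this form for the stronger SoS hierarchy, on different instances and with exponent $\Omega(1/\ell^6)$. The exponent must decay for algorithmic reasons, as an $N^{\eps}$-approximation can be found in time $N^{O(1/\eps)}$ \cite{CCK09}.

From \cite{Bam24} we take the layered setting, and the idea of refuting a solution by counting the sinks available below a vertex. The translation between makespan and Santa Claus follows Bamas, Lindermayr, Megow, Rohwedder and Schl\"oter \cite{BLM24}.

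\subsection{Overview of Techniques}
Suppose a machine is filled with small jobs, each of which has size $1$ wherever else it can run. If the machine receives a job of size $1$, then makespan below $2-\eps$ forces an $\eps$ fraction of its small jobs to leave. These have the same effect on their new machines. So a single job starts a tree of displacements, which must end on distinct empty machines that we call sinks.

At each of $\ell$ levels, a displaced job chooses among machines labelled by $r\times r$ binary matrices. We would like the last level to test the $\ell$ matrices chosen along a path. If machines recorded these matrices there would be $2^{\ell r^2}$ of them, and enumeration would solve the instance in polynomial time. So the matrices have to be tested after they have been forgotten.

{\bf Testing a forgotten matrix.} A machine labelled $M$ has a small job for each $z\in\F^{r\times\kappa}$, where $\kappa\ll r$. This job passes on only the short sketch $(z,Mz)$. At the last level a job {\em guesses} an entry of $M$, and its sink is a hash of the sketch that depends on the guess. The hash is injective in $z$ if the guess is right, and at least $2^\kappa$-to-one if it is wrong. No single job is caught guessing wrong. But if many jobs below the machine guess wrong, they run out of sinks.

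This gives instances of size $2^{O(r^2)}$ that enforce tests on $\ell r^2$ bits. For Theorem \ref{thm:sos} the tests are random parity equations. A sketch depends on all entries of $M$, so the usual low-degree reduction from parity systems does not apply. However, the parities that it reveals are matrices of low {\em rank}, and we run the argument of Grigoriev and Schoenebeck \cite{Gri01,Sch08} with rank in place of degree. For Theorem \ref{thm:sdp} the tests check that pointers held by different levels agree, which embeds a pattern matrix of Lee, Raghavendra and Steurer \cite{LRS15}.

Probing a matrix through a matrix-vector product is the square-root idea from private information retrieval and conditional disclosure of secrets \cite{CGKS95,GKW15}. Testing an assignment that is split among several parties is in the spirit of distributed PCPs \cite{ARW17,KLM19}.

\section{Technical Preliminaries}
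\subsection{Parity systems}
We need the construction of \cite{Gri01,Sch08} for a general notion of size. Let $G$ be a vector space over $\F$. Let $\|\cdot\|:G\to\mathbb{Z}_{\ge0}$ satisfy $\|0\|=0$ and $\|f+g\|\le\|f\|+\|g\|$. Consider finitely many equations $(e_\theta,c_\theta)\in G\times\F$. For a set $T$ of equations write $e_T=\sum_{\theta\in T}e_\theta$ and $c_T=\sum_{\theta\in T}c_\theta$.

\begin{lemma}\label{lem:gs}
Let $w,W\ge1$. Suppose that every nonempty $T$ with $|T|\le4W$ has $e_T\ne0$, and has $|T|<W$ if $\|e_T\|\le2w$. Then there is $L:G\to\{0,\pm1\}$ with $L(0)=1$ such that
\begin{enumerate}
\item[(i)] the matrix $(L(f+g))$, indexed by $f,g$ of size at most $w$, is psd;
\item[(ii)] $L(f+e_\theta)=(-1)^{c_\theta}L(f)$ whenever $f$ and $f+e_\theta$ have size at most $2w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $f$ derivable if $f=e_T$ for some $T$ with $|T|\le2W$. This $T$ is unique, since the symmetric difference of two such sets sums to $0$. Put $L(f)=(-1)^{c_T}$ for derivable $f$, and $L(f)=0$ otherwise. A derivable $f$ of size at most $2w$ has $|T|<W$. So in (ii), if either vector is derivable then so is the other, by adding or removing $\theta$. This proves (ii).

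For $f,g$ of size at most $w$, write $f\sim g$ if $f+g$ is derivable. If $f+g=e_T$ and $g+h=e_{T'}$ witness $f\sim g\sim h$, then $|T|,|T'|<W$. So $f+h$ is derivable and $L(f+h)=L(f+g)L(g+h)$. Thus $\sim$ is an equivalence relation and the matrix is block diagonal. In the block containing $f_0$ its entries are $L(f+f_0)L(g+f_0)$, so it is psd.
\end{proof}

A {\em pseudo-density of degree $d$} is a function $\mu:\{0,1\}^m\to\R$ with $\E[\mu]=1$ and $\E[\mu g^2]\ge0$ for all $g$ of degree at most $d/2$. Here expectations are over the uniform distribution. The following is Grigoriev's bound for Tseitin systems \cite{Gri01}.

\begin{lemma}\label{lem:tseitin}
For all large even $\ell$ there is a cubic graph on $[\ell]$, with a variable on each of its $m=3\ell/2$ edges and a parity equation on the three edges at each vertex, such that the following holds. The system has no solution. Yet there is a pseudo-density $\mu$ of degree $d=\Theta(\ell)$ with $\|\mu\|_\infty\le2^m$ and $\E[\mu v_k]=0$ for all $k$, where $v_k$ is the indicator that equation $k$ is violated.
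\end{lemma}
\begin{proof}
Take a cubic expander, in which at least $h|T|$ edges leave each set $T$ of at most $\ell/2$ vertices, for a constant $h>0$. Choose right-hand sides with odd sum, so that there is no solution. Since $e_T$ is the cut of $T$, Lemma \ref{lem:gs} applies with Hamming weight as size, $W=\lfloor\ell/8\rfloor$ and $w=\lfloor hW/3\rfloor$. Let $\mu(\zeta)=\sum_fL(f)(-1)^{f\cdot\zeta}$ and $d=2w$.
\end{proof}

\subsection{Semidefinite lifts}
The {\em psd rank} of a nonnegative matrix $Q$ is the least $R$ such that $Q_{ab}=\langle A_a,B_b\rangle$ for some $R\times R$ psd matrices $A_a,B_b$. We recall its standard connection with lifts \cite{FMP12,GPT13}.

\begin{lemma}\label{lem:fact}
Let $K$ have size at most $R$. If $x_a\in K$ and the affine functions $\phi_b$ are nonnegative on $K$, then the matrix $(\phi_b(x_a))$ has psd rank at most $R+1$.
\end{lemma}
\begin{proof}
Let $K$ be the image of the section under $\pi$. Pass to the smallest face of the psd cone that contains the section. This face is a psd cone of order at most $R$, and in it the section is strictly feasible. Duality gives $B_b\succeq0$ and $\lambda_b\ge0$ with $\phi_b(\pi(A))=\langle A,B_b\rangle+\lambda_b$ on the section. Choose preimages $A_a$ of the $x_a$, and use $\mathrm{diag}(A_a,1)$ and $\mathrm{diag}(B_b,\lambda_b)$.
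\end{proof}

For $f:\{0,1\}^m\to[0,1]$, the {\em pattern matrix} $Q_n^f$ has a row for each $m$-subset $S$ of $[n]$, a column for each $\zeta\in\{0,1\}^n$, and entries $f(\zeta_S)$.

\begin{theorem}[{\cite[Theorem 3.8]{LRS15}}]\label{thm:lrs}
There is a constant $c>0$ such that the following holds. If $\gamma\in(0,1]$ and $\E[\mu f]<-\gamma$ for a pseudo-density $\mu$ of degree $d$, then for $n\ge2m$ the psd rank of $Q_n^f$ is at least
\[
\left(\frac{c\,\gamma\, n}{d\,m^2\,\|\mu\|_\infty\log n}\right)^{d/4}
\left(\frac{\gamma}{\|\mu\|_\infty}\right)^{3/2}\sqrt{\E[f]} .
\]
\end{theorem}

\section{The Construction}\label{s:constr}
{\bf Labels and tests.} The construction takes integers $\ell,r,u\ge2$, a number $\eta\in(0,1]$, and the following data.
\begin{itemize}
\item For each $k\in[\ell]$, a nonempty set $Y_k$ of {\em labels}. A label is a tuple $y_k=(M_{k,1},\ldots,M_{k,u})$ of matrices in $\F^{r\times r}$.
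\item A nonempty list $\cT$ of {\em tests}. A test specifies a position $(a_k,b_k)\in[r]^2$ for each $k\in[\ell]$, and a set of accepted answers in $\F^\ell$.
\end{itemize}
A {\em labelling} is a tuple $y\in Y_1\times\cdots\times Y_\ell$. A test {\em rejects $y$ in round $t\in[u]$} if $(M_{k,t}[a_k,b_k])_{k\in[\ell]}$ is not an accepted answer. We call $y$ {\em valid} if no test rejects it in any round. We call it {\em far} if in every round at least an $\eta$ fraction of the tests reject it. Put
\begin{equation}\label{eq:par}
\kappa=\lceil6\ell^2/\eta\rceil,\qquad Z=2^{ur\kappa},\qquad \Omega=\cT^u,\qquad \alpha=\tfrac12e^{\eta u/8},
\end{equation}
and assume that $\alpha\ge2$.

A {\em query} is a pair $q=(\omega,\beta)$ with $\omega=(\theta_1,\ldots,\theta_u)\in\Omega$ and $\beta\in\F^{\ell\times u}$. The bit $\beta_{k,t}$ is a guess for the entry of $M_{k,t}$ read by $\theta_t$. Let $\err_k(q,y_k)$ be the number of $t$ for which this guess is wrong. The query is {\em accepting} if $\theta_t$ accepts $(\beta_{k,t})_{k\in[\ell]}$ for every $t$.

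\medskip
{\bf Sketches.} Let $H=(\F^{r\times\kappa})^u$ and $\cX=(\F^{r\times\kappa}\times\F^{r\times\kappa})^u$, so $|H|=Z$ and $|\cX|=Z^2$. A label $y_k$ has the $Z$ {\em sketches}
\[
V(y_k)=\big\{\,((z_t,M_{k,t}z_t))_{t\in[u]}\ :\ (z_1,\ldots,z_u)\in H\,\big\}\subseteq\cX .
\]
For a query $q$ and $k\in[\ell]$ we define $h_{q,k}:\cX\to H$ separately in each round $t$. Let $(a,b)$ be the $k$-th position of $\theta_t$. The $t$-th pair $(z,v)$ is mapped to the matrix obtained from $z$ by replacing its row $z[b]$ with $v[a]+(1+\beta_{k,t})z[b]$.

\begin{lemma}\label{lem:hash}
$|h_{q,k}(V(y_k))|=Z\cdot2^{-\kappa\cdot\err_k(q,y_k)}$. In particular, $h_{q,k}$ is injective on $V(y_k)$ if $\err_k(q,y_k)=0$.
\end{lemma}
\begin{proof}
Fix a round $t$ and let $M=M_{k,t}$. On the pair $(z,Mz)$, the new row $b$ is
\[
(1+\beta_{k,t}+M[a,b])\,z[b]+\sum_{b'\ne b}M[a,b']\,z[b'],
\]
and the other rows of $z$ are kept. If the guess is right, the coefficient of $z[b]$ is $1$, and the map is a bijection in $z$. Otherwise the coefficient is $0$, and the image has $2^{(r-1)\kappa}$ elements. Now multiply over the rounds.
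\end{proof}

For $s=(\xi_1,\ldots,\xi_\ell)\in\cX^\ell$ write $h_q(s)=(h_{q,1}(\xi_1),\ldots,h_{q,\ell}(\xi_\ell))$.

\medskip
{\bf The instance.} The instance $I$ has the following machines.
\begin{itemize}
\item At level $k\in[\ell]$, a machine $(s,y_k)$ for each $s\in\cX^{k-1}$ and $y_k\in Y_k$.
\item At level $\ell+1$, a machine $s$ for each $s\in\cX^\ell$.
\item A {\em sink} $(q,g)$ for each accepting query $q$ and each $g\in H^\ell$.
\end{itemize}
In the first two cases we call $s$ the {\em history} of the machine. The jobs are as follows, and all sizes not listed are infinite.
\begin{itemize}
\item The {\em root job} has size $1$ on every machine of level $1$.
\item Machine $(s,y_k)$ is the {\em home} of one job for each $\xi\in V(y_k)$. This job has size $1/Z$ at home, and size $1$ on every machine of level $k+1$ with history $(s,\xi)$.
\item Machine $s$ of level $\ell+1$ is the home of one job for each $\omega\in\Omega$. This job has size $1/|\Omega|$ at home, and size $1$ on the sink $(q,h_q(s))$ for every accepting query of the form $q=(\omega,\beta)$.
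\end{itemize}
A job placed on a machine other than its home is a {\em visitor}. The root job is always a visitor. Visitors have size $1$, and the home jobs of a non-sink machine have total size $1$.

There are $|\Omega|2^{u\ell}\le|\Omega|Z^\ell$ queries. So with $Y=\max_k|Y_k|$,
\begin{equation}\label{eq:size}
Y\le N\le(2\ell+4)\,Y\,|\Omega|\,Z^{2\ell}.
\end{equation}
We also use the larger instance $I^+$, defined in the same way but treating every query as accepting. Thus $I$ is obtained from $I^+$ by deleting some sinks.

\section{Analysis of the Construction}
\subsection{Labellings give schedules}
Each labelling $y$ defines a schedule $\sigma_y$ of $I^+$. Call a machine of level $k\le\ell+1$ {\em active} if its history lies in $V(y_1)\times\cdots\times V(y_{k-1})$ and, when $k\le\ell$, its label is $y_k$. There are $Z^{k-1}$ active machines at level $k$.

The root job goes to the active machine of level $1$. The jobs of inactive machines stay at home. Job $\xi$ of an active machine $(s,y_k)$ goes to the active machine with history $(s,\xi)$. Job $\omega$ of an active machine $s$ of level $\ell+1$ goes to the sink $(q,h_q(s))$, where $q=(\omega,\beta)$ is the query whose guesses are all right.

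\begin{lemma}\label{lem:complete}
In $\sigma_y$ each non-sink machine has load $1$, and each sink has load $0$ or $1$. If $y$ is valid, then $\sigma_y$ is a schedule of $I$.
\end{lemma}
\begin{proof}
An inactive machine holds exactly its home jobs. An active machine holds exactly one visitor. Two jobs on the same sink have the same query $q$, and hence the same $\omega$. By Lemma \ref{lem:hash}, $h_q$ is injective on $V(y_1)\times\cdots\times V(y_\ell)$, so they also have the same home and are the same job. If $y$ is valid, every query used is accepting.
\end{proof}

\subsection{Schedules give labellings}
\begin{lemma}\label{lem:sound}
Consider a schedule of $I$ with makespan less than $2-1/\alpha$. Then there is a labelling $y$ that is not far, such that for each $k\in[\ell]$ some machine of level $k$ with label $y_k$ has a visitor.
\end{lemma}
\begin{proof}
Every machine has at most one visitor. If a non-sink machine has a visitor, then more than a $1/\alpha$ fraction of its home jobs are visitors elsewhere.

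We grow a tree from the machine that holds the root job. At a machine of level at most $\ell$, choose $\lceil Z/\alpha\rceil$ of its home jobs that have left. At level $\ell+1$ choose $\lceil|\Omega|/\alpha\rceil$ of them. The children are the machines holding the chosen jobs. No machine is reached twice, because its unique visitor determines its parent. In particular, the leaves are distinct sinks.

Let $\tau=\eta u/(2\ell)$. Call a leaf $(q,g)$ {\em $k$-bad} if $\err_k(q,y_k)\ge\tau$, where $y_k$ is the label of its ancestor at level $k$.

\begin{claim}
For each $k\in[\ell]$, less than a $1/(2\ell)$ fraction of the leaves are $k$-bad.
\end{claim}
\begin{proof}
It suffices to show this for the leaves below a fixed tree node $(s,y_k)$. There are at least $(Z/\alpha)^{\ell-k+1}|\Omega|/\alpha$ of them.

We count the sinks $(q,g)$ that can be $k$-bad leaves below this node. There are at most $|\Omega|2^{u\ell}$ choices for $q$. The coordinates $g_1,\ldots,g_{k-1}$ are then determined by $s$. The coordinate $g_k$ lies in $h_{q,k}(V(y_k))$, which has at most $Z2^{-\kappa\tau}$ elements by Lemma \ref{lem:hash}. Each of the last $\ell-k$ coordinates has $Z$ possible values. As the leaves are distinct, the fraction that is $k$-bad is at most
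\[
\alpha^{\ell+1}\,2^{u\ell-\kappa\tau}\le2^{u\ell/2+u\ell-3u\ell}<\frac1{2\ell}.
\]
Here we used $\alpha\le2^{u/4}$ and $\kappa\tau\ge3u\ell$, which follow from \eqref{eq:par}.
\end{proof}

So more than half of the leaves are not $k$-bad for any $k$. Hence some tree node of level $\ell+1$ has more than $|\Omega|/(2\alpha)$ such children. Let $y$ be the labelling given by its ancestors, all of which have visitors.

These children hold jobs with distinct $\omega$. The query of each one is accepting, and has fewer than $\ell\tau=\eta u/2$ wrong guesses in total. If $\theta_t$ rejects $y$ in round $t$, then an accepting query must guess wrong in that round. So for more than a $1/(2\alpha)$ fraction of all $\omega\in\Omega$, there are fewer than $\eta u/2$ rejecting rounds.

Suppose $y$ were far. For uniformly random $\omega$ the rounds would reject independently, each with probability at least $\eta$. By the Chernoff bound, the fraction above would be at most $e^{-\eta u/8}=1/(2\alpha)$. So $y$ is not far.
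\end{proof}

\section{Applications}
\subsection{The sum-of-squares hierarchy}
We prove Theorem \ref{thm:sos}. We may assume that $D$ is large. Set
\[
\ell=4(D+1),\quad \eta=\tfrac14,\quad \kappa=24\ell^2,\quad W=\ell(\kappa+1),\quad r=2^{15}W,\quad u=\lceil32\ln(2/\eps)\rceil .
\]
Then $\alpha\ge1/\eps$. Each $Y_k$ consists of all $u$-tuples of matrices.

\medskip
{\bf The tests.} There are $16\ell r^2$ tests. Test $\theta$ has a bit $c_\theta$, and accepts the answers whose sum is $c_\theta$. Let $G=(\F^{r\times r})^\ell$. Let $e_\theta\in G$ have in its $k$-th component a single $1$, at the $k$-th position of $\theta$.

\begin{lemma}\label{lem:random}
The tests can be chosen so that
\begin{enumerate}
\item[(a)] every labelling is far;
\item[(b)] for every nonempty set $T$ of at most $4W$ tests, more than $\ell/2$ components of $e_T$ have rank greater than $|T|/2$.
\end{enumerate}
\end{lemma}
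\begin{proof}
Choose all positions and bits independently and uniformly. Each test rejects a fixed $\ell$-tuple of matrices with probability $1/2$. By Hoeffding's inequality, fewer than a quarter of the tests reject it with probability at most $e^{-2\ell r^2}$. There are $2^{\ell r^2}$ tuples, so (a) fails with probability less than $1/2$.

For (b), fix $T$ with $|T|=\nu\le4W$. The case $\nu=1$ is trivial, so let $\nu\ge2$. Fix a component, and reveal its $\nu$ positions in order. Call a position stale if it shares a row or a column with an earlier one. Given the past, this has probability at most $2\nu/r\le2^{-12}$. The positions that are not stale lie in distinct rows and columns, and each stale position changes the rank by at most one. So rank at most $\nu/2$ requires at least $\nu/4$ stale positions. This has probability at most $2^\nu(2^{-12})^{\nu/4}=4^{-\nu}$.

The components are independent, so this happens in at least $\ell/2$ of them with probability at most $2^{\ell-\nu\ell}\le2^{-\nu\ell/2}$. Thus (b) fails with probability at most $\sum_{\nu\ge2}(|\cT|2^{-\ell/2})^\nu$. This is less than $1/2$ for large $\ell$, since $|\cT|$ is polynomial in $\ell$.
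\end{proof}

By (a) and Lemma \ref{lem:sound}, every schedule of $I$ has makespan at least $2-\eps$. By \eqref{eq:size}, $\log N=O(ur^2)=O(D^6\log(1/\eps))$. It remains to give the pseudo-schedule.

\medskip
{\bf Rank as size.} For $f=(F_1,\ldots,F_\ell)\in G$, let $\|f\|$ be the least integer $\lambda\ge0$ such that all but at most $\lambda$ of the $F_k$ have rank at most $\lambda(\kappa+1)$. This is subadditive, and $\|e_\theta\|\le1$.

Let $T$ be nonempty with $|T|\le4W$. By (b), $e_T\ne0$. If $\|e_T\|\le\ell/2$, then by (b) some component of $e_T$ has rank greater than $|T|/2$ and at most $(\ell/2)(\kappa+1)$. This gives $|T|<W$. So Lemma \ref{lem:gs} applies with $w=\ell/4$, and gives a function $L$.

The real functions of a labelling $y$ have the Fourier basis
\[
\chi_{f_1,\ldots,f_u}(y)=\prod_{t=1}^u(-1)^{\langle f_t,\,(M_{1,t},\ldots,M_{\ell,t})\rangle},\qquad f_1,\ldots,f_u\in G,
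\]
where the inner product is taken entrywise. Define a linear functional by $\Lambda(\chi_{f_1,\ldots,f_u})=\prod_tL(f_t)$. Say that a function has {\em complexity} at most $\lambda$ if its expansion only uses characters with $\|f_t\|\le\lambda$ for all $t$. The complexity of a product is at most the sum of the complexities.

\begin{claim}\label{cl:cx}
Each coordinate $x_{ij}$ of $\sigma_y$, as a function of $y$, has complexity at most $2$.
\end{claim}
\begin{proof}
First suppose that $i$ is not the home of $j$. Then $x_{ij}=1$ is a conjunction of conditions of three kinds.
\begin{itemize}
\item At most two of the labels $y_k$ have prescribed values.
\item For each $(k,t)$, there is at most one condition $M_{k,t}z=v$, with $z\in\F^{r\times\kappa}$.
\item For each $(k,t)$, at most one entry $M_{k,t}[a,b]$ has a prescribed value.
\end{itemize}
These are affine equations over $\F$. So the Fourier expansion of $x_{ij}$ is supported on the span of their linear forms. Consider a form in this span, and a level $k$ other than the two exceptional ones. Every row of its $(k,t)$ component lies in the span of the $\kappa$ columns of $z$ and the $b$-th unit vector. So this component has rank at most $\kappa+1$.

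If $i$ is the home of $j$, then $x_{ij}$ is $1$ minus a sum of coordinates of the kind just treated.
\end{proof}

For a polynomial $g$ in the variables of $I^+$, define $\pE[g]=\Lambda\big(y\mapsto g(\sigma_y)\big)$.

\begin{lemma}\label{lem:pe}
The functional $\pE$ has the following properties.
\begin{enumerate}
\item[(P1)] $\pE[1]=1$, and $\pE[g]=0$ if $g$ vanishes on every $\sigma_y$.
\item[(P2)] $\pE[g^2]\ge0$ if $\deg g\le(D+1)/2$.
\item[(P3)] $\pE[g\,x_{ij}]=0$ if $i$ is a sink of $I^+$ that is not in $I$, and $\deg g\le D-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(P1) is immediate. In (P2), $g(\sigma_y)$ has complexity at most $D+1=w$ by Claim \ref{cl:cx}. On such functions, the quadratic form $\phi\mapsto\Lambda(\phi^2)$ is the $u$-th tensor power of the psd matrix in Lemma \ref{lem:gs}(i).

In (P3), the query of sink $i$ is not accepting. So there is a round $t$ in which its test $\theta$ does not accept its guesses. Let $\chi$ be the character with $f_t=e_\theta$ and all other entries $0$. The schedule $\sigma_y$ only uses right guesses, so $\chi(y)=-(-1)^{c_\theta}$ whenever $x_{ij}=1$. Hence the function $\phi(y)=(g\,x_{ij})(\sigma_y)$ satisfies $\phi\chi=-(-1)^{c_\theta}\phi$. On the other hand, $\phi$ has complexity at most $2D=2w-2$, so Lemma \ref{lem:gs}(ii) gives $\Lambda(\phi\chi)=(-1)^{c_\theta}\Lambda(\phi)$. Therefore $\Lambda(\phi)=0$.
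\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sos}]
Restrict $\pE$ to polynomials in the variables of $I$. Positivity is (P2), and the constraints $x_{ij}^2=x_{ij}$ follow from (P1). The assignment constraints of $I^+$ hold by (P1). They differ from those of $I$ only in terms that vanish by (P3).

Finally, let $\psi_i=1-\sum_jp_{ij}x_{ij}$ for a machine $i$ of $I$. By Lemma \ref{lem:complete}, $\psi_i=\psi_i^2$ on every $\sigma_y$. So for $\deg g\le(D-1)/2$ we have $\pE[g^2\psi_i]=\pE[(g\psi_i)^2]\ge0$ by (P1) and (P2).
\end{proof}

{\em Remark:} In $\sigma_y$ a machine holds either one visitor alone, or exactly its home jobs (none, for a sink). The indicators of these configurations are $x_{ij}$, and $1$ minus the sum of the $x_{ij}$ over possible visitors $j$. Substitute these affine functions for the corresponding variables of the configuration LP, and $0$ for the others. By (P1)--(P3), this gives a degree-$D$ SoS solution of that program too.

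\subsection{The Santa Claus problem}
Here there is a $0$-$1$ variable for each player and item. The constraints say that each item is used at most once, and that each player gets value at least $1$. Degree-$D$ SoS is defined for these constraints as before.

\begin{proof}[Proof of Corollary \ref{cor:santa}]
Start from the instance $I$ of Theorem \ref{thm:sos}. Create a {\em slot} item for each machine, and a {\em token} item for each job other than the root job. The players are the jobs and the non-sink machines. A job has value $1$ for its token, and for the slot of each machine that it can visit. A machine $i$ has value $1$ for its slot, and value $p_{ij}$ for the token of each home job $j$. All other values are $0$.

Suppose some allocation gives every player value more than $\eps$. Keep a job at home if it holds its token. Otherwise send it to a machine that it can visit and whose slot it holds. Then each machine has at most one visitor. A non-sink machine with a visitor does not hold its own slot. So it holds tokens of total value more than $\eps$, and the corresponding jobs have left. The makespan is thus less than $2-\eps$, a contradiction.

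Conversely, $\sigma_y$ gives an allocation in the instance built from $I^+$. A job at home takes its token. A visitor takes the slot of the machine it visits, and its token (if any) goes to its home. A non-sink machine with no visitor takes its own slot. The allocation variables are affine functions of the $x_{ij}$. Every player gets value exactly $1$, and every item constraint has slack $0$ or $1$. So (P1) and (P2) give all the SoS constraints, and (P3) lets us remove the slots of the deleted sinks.
\end{proof}

\subsection{Arbitrary linear and semidefinite relaxations}
We prove Theorem \ref{thm:sdp}. Let $\ell$ be large and even. Take the cubic graph with $m=3\ell/2$ edges, the indicators $v_k$ and the pseudo-density $\mu$ from Lemma \ref{lem:tseitin}. Set
\[
\eta=\frac1{6\ell},\quad \kappa=36\ell^3,\quad u=48\ell^2,\quad r=180\,\ell u\kappa,\quad B=\frac{r^2}{18},\quad n=2^B .
\]
Then $\alpha=e^\ell/2$, $Z^\ell=n^{1/10}$ and $\log n=\Theta(\ell^{12})$.

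\medskip
{\bf The labels and tests.} By the Gilbert--Varshamov bound, the elements of $[n]$ can be encoded by words of $6B$ bits so that any two words differ in at least a quarter of their positions. A label of vertex $k$ assigns a {\em pointer} in $[n]$ to each of the three edges at $k$. We write the three codewords into one $r\times r$ matrix, and use this matrix in all $u$ rounds. So $|Y_k|=n^3$.

There is a test for each edge and each of the $6B$ positions. It reads that bit of the edge's codeword at both endpoints, and accepts if the two bits agree. At the other vertices it reads the entry $(1,1)$ and ignores it.

If the endpoints of every edge agree on its pointer, the labelling is valid. Otherwise at least a $1/(4m)=\eta$ fraction of the tests reject it in every round, so it is far. By \eqref{eq:size}, $n^3\le N\le n^4$ for large $\ell$. In particular $\log N=\Theta(\ell^{12})$, and so
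\[
\rho:=2-2^{-(\log N)^{1/13}}<2-1/\alpha,\qquad\qquad \delta:=N^{-1/40}\ge n^{-1/10}.
\]

{\bf The forbidden sets.} Let $\zeta\in\{0,1\}^n$. A label of vertex $k$ points to three bits of $\zeta$. Call the label {\em $\zeta$-violating} if these bits violate equation $k$. Let $F_\zeta$ consist of the pairs $(i,j)$ such that machine $i$ has a $\zeta$-violating label and $j$ is a possible visitor of $i$.

\begin{claim}\label{cl:forbid}
Every schedule of $I$ with makespan at most $\rho$ uses a pair of $F_\zeta$.
\end{claim}
\begin{proof}
The labelling $y$ given by Lemma \ref{lem:sound} is not far, so it assigns a single pointer to each edge. Reading $\zeta$ at these pointers gives an assignment to the edges, and this violates some equation $k$. So $y_k$ is $\zeta$-violating, and some machine with this label has a visitor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sdp}]
Let $K$ be a relaxation of $I$ of size $R$, with gap at most $\rho$ and tolerance $\delta$. By Claim \ref{cl:forbid}, the affine functions
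\[
\phi_\zeta(x)=Z^{-\ell}\Big(\sum_{(i,j)\in F_\zeta}x_{ij}-\delta\Big)
\]
are nonnegative on $K$.

An $m$-subset $S$ of $[n]$ defines a valid labelling $y(S)$, in which the edges, in a fixed order, point to the elements of $S$ in increasing order. By Lemma \ref{lem:complete}, $\sigma_{y(S)}\in K$. At level $k$, exactly $Z^{k-1}$ machines have a visitor in this schedule, and they all have label $y(S)_k$. Therefore
\[
\phi_\zeta(\sigma_{y(S)})=f(\zeta_S),\qquad\text{where}\quad f=Z^{-\ell}\Big(\sum_{k=1}^\ell Z^{k-1}v_k-\delta\Big).
\]
By Lemma \ref{lem:fact}, the pattern matrix $Q_n^f$ has psd rank at most $R+1$.

Some equation is always violated, so $n^{-1/10}/2\le f\le1$. On the other hand, $\E[\mu f]=-\delta Z^{-\ell}\le-n^{-1/5}$. We apply Theorem \ref{thm:lrs} with $\gamma=n^{-1/5}/2$. The quantities $d$, $m$, $\log n$ and $\|\mu\|_\infty\le2^m$ are all $n^{o(1)}$. So $R+1\ge n^{d/8-1}$ for large $\ell$. Since $d=\Theta(\ell)$ and $N\le n^4$, this gives
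\[
R\ge N^{\Omega(\ell)}=N^{\Omega((\log N)^{1/12})}\ge N^{(\log N)^{1/13}}.\qedhere
\]
\end{proof}

\section{Concluding Remarks}
Our theorems are about relaxations. They do not show that beating $2$ is NP-hard, and they leave room for a $(2-\eps)$-approximation in time $N^{O(\log N)}$. Whether such an algorithm exists seems to us the main remaining question.

Theorem \ref{thm:sos} needs no tolerance, but we do not know how to prove Theorem \ref{thm:sdp} with tolerance $0$. We have not optimized the exponents. In particular, the dependence $N^{\Omega(1/D)}$ conjectured in \cite{Bam24} for Santa Claus remains open.

\end{document}
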